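\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Reg}{\mathcal R}
\newcommand{\Sing}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\R}{\mathbb R}
\newcommand{\tM}{\widetilde M}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Rigidity of phases]{Rigidity of the phases of the geometric potential in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equilibrium states of the geometric potential $\varphi^u$ for the geodesic flow of a closed nonpositively curved manifold of any dimension. We prove that every ergodic one lives on complete totally geodesic submanifolds along which all mixed sectional curvatures vanish, and that every such submanifold gives rise to an equilibrium state. In rank one, the Liouville measure is therefore the only equilibrium state exactly when the universal cover has no proper submanifold of this kind. This is also the exact condition for exponential large deviations. When the universal cover contains no flat plane, we show that these submanifolds, other than geodesics, are parallel to lifts of finitely many closed ones. We then list all the equilibrium states and decide when the family $q\varphi^u$ has a phase transition at $q=1$.
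\end{abstract}

\maketitle

\section{Introduction}

Thermodynamic formalism selects invariant measures by a variational principle, and its phase transitions occur where several measures compete. A central role belongs to the \emph{geometric potential}, whose equilibrium states are the measures with entropy equal to the sum of their positive Lyapunov exponents. The geodesic flow of a closed negatively curved manifold has only one such measure, the Liouville measure.

Other phases can appear in nonpositive curvature. Burns, Buzzi, Fisher and Sawyer \cite{BBFS} found all of them for surfaces: apart from the Liouville measure on the regular set, they are the measures carried by geodesics of zero curvature. In higher dimension the singular set is much richer. It may have positive entropy and positive exponents, and it may or may not carry an equilibrium state. The authors of \cite{BBFS} asked which conditions force a phase transition there.

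In this paper we show that, in every dimension, the extra phases of the geometric potential have a single cause: a totally geodesic submanifold whose normal directions have zero curvature. This is a measure rigidity theorem in variable curvature. Entropy theory shows that the support of an equilibrium state is preserved by certain smooth vector fields built from the curvature tensor. We use recurrence to compute the distribution generated by their brackets, and find that its leaves project to totally geodesic submanifolds. A counting argument shows that these submanifolds close up in the absence of flats.

\section{Precise statements and previous results}

Throughout, $M=\tM/\Gamma$ is a closed connected $C^\infty$ Riemannian manifold of dimension $n\ge2$ and nonpositive sectional curvature. We write $f^t$ for the geodesic flow on $T^1M$ and $m$ for the Liouville probability measure. The \emph{singular set} $\Sing$ consists of the vectors whose geodesic has a nonzero perpendicular parallel Jacobi field. Its complement is the \emph{regular set} $\Reg$, and $M$ has \emph{rank one} if $\Reg\ne\emptyset$. In that case $\Reg$ is open and dense, $\Gamma$ acts minimally on the sphere at infinity \cite{Ba}, and the normalized restriction $\mu_L$ of $m$ to $\Reg$ is ergodic \cite{BB,Bu}.

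For a continuous function $\varphi$ and a compact invariant set $Z$, the \emph{pressure} $P(Z,\varphi)$ is the supremum of $h(\mu)+\int\varphi\,d\mu$ over the invariant probability measures on $Z$. We omit $Z$ when $Z=T^1M$, and the maximizers are then the \emph{equilibrium states}. Entropy is upper semicontinuous \cite{Ne}. So the supremum is attained, and the one-sided derivatives of $s\mapsto P(\varphi+sg)$ at $0$ are the extreme values of $\int g\,d\mu$ over the equilibrium states of $\varphi$ \cite{Wa}.

Let $E^u$ be the bundle of unstable Jacobi fields. The \emph{geometric potential} is
$$
\varphi^u(v)=-\frac{d}{dt}\Big|_{t=0}\log\det\bigl(df^t|_{E^u(v)}\bigr).
$$
Ruelle's inequality and Pesin's formula \cite{BP} give $P(\varphi^u)=0$. A \emph{phase transition} is a point where $q\mapsto P(q\varphi^u)$ is not differentiable.

For rank one surfaces with $\Sing\neq\emptyset$ there is a phase transition at $q=1$ \cite{BG} and none for $q<1$ \cite{BCFT}. The equilibrium states at $q=1$ were determined in \cite{BBFS}. In any dimension, Theorem A of \cite{BCFT} says that $q\varphi^u$ has a unique equilibrium state if $M$ has rank one and $P(\Sing,q\varphi^u)<P(q\varphi^u)$. Another proof is in \cite{LP}. These results do not say when this gap holds at $q=1$, or what the equilibrium states are when it fails. Examples with both behaviours are discussed in \cite{BBFS,BCFT,CLMT}. The following notion accounts for them.

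\begin{definition}
A complete connected totally geodesic submanifold $N\subset\tM$ of positive dimension is \emph{neutral} if every plane spanned by a vector tangent to $N$ and a vector normal to $N$ has curvature zero. It is \emph{proper} if $N\ne\tM$.
\end{definition}

The vectors tangent to a proper neutral submanifold are singular. On a surface, the proper neutral submanifolds are the geodesics of zero curvature. Our main result is the following.

\begin{theorem}\label{t:main}
Let $\mu$ be an ergodic equilibrium state for $\varphi^u$. For $\mu$-a.e.~$v$, each lift of $v$ is tangent to a neutral submanifold $N$, and all vectors of $T^1N$ asymptotic to this lift project into the support of $\mu$. If $M$ has rank one and $\mu\ne\mu_L$, then $N$ is proper.

Conversely, for every neutral submanifold $N$, the closure of the projection of $T^1N$ to $T^1M$ carries an equilibrium state for $\varphi^u$.
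\end{theorem}

\begin{theorem}\label{t:criterion}
If $M$ has rank one, the following are equivalent.
\begin{enumerate}[\upshape(i)]
\item $\tM$ has no proper neutral submanifold.
\item $\mu_L$ is the only equilibrium state for $\varphi^u$.
\item $P(\Sing,\varphi^u)<0$.
\item For every continuous $g$ and every $\epsilon>0$, the quantity
$$
m\Bigl\{v:\Bigl|\frac1T\int_0^Tg(f^tv)\,dt-\int g\,d\mu_L\Bigr|\ge\epsilon\Bigr\}
$$
decays exponentially as $T\to\infty$.
\end{enumerate}
If these hold, there is no phase transition in a neighborhood of $q=1$. If they fail, the quantity in \textup{(iv)} is bounded below by a power of $1/T$ for some smooth $g$ and some $\epsilon$.
\end{theorem}

When $\tM$ contains no flat plane, or equivalently $\Gamma$ is Gromov hyperbolic, we can list all the phases.

\begin{theorem}\label{t:list}
Suppose that $\tM$ contains no flat plane. There are finitely many convex subsets of $\tM$ that are Riemannian products $\tM_j\times\Theta_j$ with $\Theta_j$ compact, and subgroups $\Lambda_j\subset\Gamma$ acting on them by product isometries, with the following properties.
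\begin{enumerate}[\upshape(a)]
\item Each $M_j=\tM_j/\Lambda_j$ is a closed rank one manifold with a totally geodesic immersion in $M$. For each $j$ some slice $\tM_j\times\{c\}$ is neutral, and every neutral submanifold of dimension at least two is a $\Gamma$-translate of a slice.
\item Let $G_j$ be the closure of the image of $\Lambda_j$ in $\mathrm{Isom}(\Theta_j)$. The ergodic equilibrium states for $\varphi^u$ are the ergodic measures carried by neutral geodesics, and the images in $T^1M$ of the measures $\mu_L(M_j)\otimes\theta$ on $(T^1\tM_j\times\Theta_j)/\Lambda_j$. Here $\theta$ is the invariant probability measure on a $G_j$-orbit of neutral slices.
\item There is a phase transition at $q=1$ if and only if there is a neutral geodesic or $h(\mu_L(M_j))\ne h(\mu_L)$ for some $j$.
\end{enumerate}
\end{theorem}

One of the $M_j$ is $M$ itself, and the others can occur. Take a closed hyperbolic manifold of dimension at least three with a closed embedded two-sided totally geodesic hypersurface. Near the hypersurface the metric is $dr^2+\cosh^2(r)\,g_0$. Replace $\cosh$ on a short interval by an even convex function whose second derivative vanishes only at $0$. The hypersurface then lifts to neutral submanifolds and carries a singular equilibrium state of positive entropy.

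Theorems \ref{t:criterion} and \ref{t:list} address Question 2.4 of \cite{BBFS} at the critical parameter $q=1$. They say nothing about parameters far from $1$. The conditions of Theorem \ref{t:criterion} imply that $m(\Sing)=0$. Rodriguez Hertz, Rodriguez Hertz and Wu \cite{RRW} have proved this equality for all rank one surfaces and announced it in all dimensions; we do not use their result.

As in \cite{BBFS}, our starting point is the theorem of Ledrappier and Young \cite{LY}. Taking brackets of stable and unstable directions is an idea from the theory of accessibility \cite{Br,Su}. The use of recurrence to make geometric data constant along geodesics goes back to the work on rank rigidity \cite{BBE,BBS}. Closing and finiteness theorems for totally geodesic hypersurfaces are due to Zeghib \cite{Ze} in constant curvature and to Filip, Fisher and Lowe \cite{FFL} for analytic metrics. Our proof of Theorem \ref{t:list}(a) uses neutrality instead. We leave two questions open.

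\begin{question}
What replaces Theorem \ref{t:list} when $\tM$ contains flats?
\end{question}

\begin{question}
Do the conditions of Theorem \ref{t:criterion} imply exponential mixing of $\mu_L$?
\end{question}

\section{Jacobi fields and neutral submanifolds}

We refer to \cite{Eb96,HI} for the facts recalled here. Let $\pi$ be the footpoint projection and $\gamma_v$ the geodesic with initial vector $v$. A tangent vector to $T^1M$ at $v$ is a pair $(Y,W)$, with horizontal part $Y\in T_{\pi v}M$ and vertical part $W\in v^\perp$. The flow is generated by $X=(v,0)$, and $df^t(Y,W)=(J(t),J'(t))$, where
$$
J''=KJ,\qquad (J,J')(0)=(Y,W),\qquad K_vY=-R(Y,v)v .
$$
The operator $K$ is symmetric and nonnegative. We always work in parallel frames along geodesics.

The stable and unstable Jacobi fields with initial value $Y\perp v$ have initial derivatives $-U^sY$ and $U^uY$. The operators $U^s$ and $U^u$ are symmetric, nonnegative and continuous in $v$, and we extend them by $0$ on $\R v$. For $v\in T^1\tM$, let $a_v(y)$ be the unit vector at $y$ asymptotic to $v$. It is continuous in $(v,y)$ and $C^1$ in $y$, with covariant derivative $-U^s$. The potential $\varphi^u$ differs from $-\tr U^u$ by the derivative of a continuous function along the flow. So we may and do take $\varphi^u=-\tr U^u$.

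Let $\cP(v)\subset v^\perp$ be the space of initial values of perpendicular parallel Jacobi fields, and let $\cQ(v)$ be its orthogonal complement in $v^\perp$. Both are parallel along the flow. The space $\cP=v^\perp\cap\ker U^s\cap\ker U^u$ is upper semicontinuous in $v$, and the images of $K$, $U^s$ and $U^u$ lie in $\cQ$. We obtain an invariant splitting
$$
T_vT^1M=\R X\oplus(\cP\times\cP)\oplus(\cQ\times\cQ).
$$
On $\cP\times\cP$ the flow acts by the shear $(Y,W)\mapsto(Y+tW,W)$. Since $U^s+U^u$ is invertible on $\cQ$, we have $\cQ\times\cQ=F^s\oplus F^u$, where
$$
F^s=\{(Y,-U^sY):Y\in\cQ\},\qquad F^u=\{(Y,U^uY):Y\in\cQ\}.
$$

\begin{lemma}\label{l:exp}
For every ergodic measure, the Lyapunov exponents are negative on $F^s$, positive on $F^u$, and zero on $\R X\oplus(\cP\times\cP)$.
\end{lemma}

\begin{proof}
Suppose $Y\perp v$ and $U^sY=0$. The stable field with initial value $Y$ has convex nonincreasing squared length, with zero derivative at $0$. It is therefore parallel for $t\ge0$. Hence $\dim\ker U^s$ is nondecreasing along orbits, and so is constant along almost every orbit. On such an orbit $v^\perp\cap\ker U^s=\cP$, so $U^s$ is positive definite on $\cQ$. A stable field satisfies $(\log|J|)'=-\langle U^sJ,J\rangle/|J|^2$, and Birkhoff's theorem gives the claim for $F^s$. The case of $F^u$ is symmetric, and the last claim is clear.
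\end{proof}

Thus $-\int\varphi^u\,d\mu$ is the sum of the positive exponents of $\mu$. As the flow preserves volume, an equilibrium state for $\varphi^u$ satisfies Pesin's entropy formula for both $f^1$ and $f^{-1}$.

If $N$ is neutral, $v\in T^1N$ and $E$ is normal to $N$, then $\langle K_vE,E\rangle=0$ and so $K_vE=0$. Parallel normal fields along $\gamma_v$ are therefore Jacobi fields. Consequently the geometric potentials of $N$ and $\tM$ agree on $T^1N$, and a neutral submanifold of $N$ is neutral in $\tM$.

\begin{lemma}\label{l:slow}
There is $\eta_0\in(0,1)$ with the following property. If $N$ is neutral and $w$ is within $\eta\le\eta_0$ of $T^1N$, then $f^tw$ is within $\eta^{1/2}$ of $T^1N$ for $|t|\le\eta^{-1/4}$.
\end{lemma}

\begin{proof}
Write $\gamma_w(t)=\exp y(t)$, with $y(t)$ in the normal bundle of $N$. Near $T^1N$, the quantity $|y|+|y'|$ is comparable to the distance from $f^tw$ to $T^1N$, and $y''$ is a smooth function of $f^tw$. This function vanishes on $T^1N$. So does its linearization, which is given by the normal Jacobi equation. Hence $|y''|\le C(|y|+|y'|)^2$. The constants are independent of $N$, because $N$ is totally geodesic and $M$ is compact.

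As long as $|y|+|y'|\le\eta^{2/3}$ and $|t|\le\eta^{-1/4}$, integration gives $|y'|\le C'\eta$ and $|y|\le C'\eta^{3/4}$. For small $\eta$, the bound $\eta^{2/3}$ is therefore never reached.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

Fix an ergodic equilibrium state $\mu$ for $\varphi^u$, and let $A$ be its support. Call a subset of $A$ \emph{large} if it is relatively open, invariant and of full measure. Large sets are dense in $A$. By ergodicity, an invariant integer-valued semicontinuous function on a large set is constant on a smaller large set. A continuous identity that holds almost everywhere on a large set holds everywhere on it.

\subsection*{Vector fields that preserve the support}

\begin{lemma}\label{l:LY}
For $\mu$-a.e.~$v$, the Pesin stable manifold $W^s(v)$ is complete, lies in $A$, and has tangent space $F^s$ at each of its points. The same holds for $W^u(v)$ and $F^u$.
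\end{lemma}

\begin{proof}
By \cite[Theorem A and Corollary 6.1.4]{LY}, a measure satisfying the entropy formula has conditional measures on unstable manifolds with strictly positive densities. Zero exponents are allowed there. Applying this to $f^{-1}$, we see that for a.e.~$v$ some compact ball about $v$ in $W^s(v)$ lies in $A$.

Every vector tangent to $W^s(v)$ is contracted to zero by the flow. So it corresponds to a stable Jacobi field orthogonal to all parallel Jacobi fields, and it belongs to $F^s$. By dominated convergence, any curve of finite length in $W^s(v)$ that starts at $v$ is mapped by $f^t$ to curves whose lengths tend to $0$. By recurrence, one of these images lies in a compact ball of $W^s(f^tv)$ contained in $A$. Hence $W^s(v)$ is complete and lies in $A$.

Finally, upper semicontinuity shows that $\dim\cP$ is everywhere on $A$ at least its almost sure value. So $\dim F^s\le\dim W^s(v)$ on $A$, and the tangent spaces are all of $F^s$.
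\end{proof}

Let $\cG$ be the set of smooth vector fields on $T^1M$ whose values on $A$ lie in $\R X\oplus(\cQ\times\cQ)$.

\begin{lemma}\label{l:bony}
The fields in $\cG$ span $\R X\oplus(\cQ\times\cQ)$ at every point of $A$, and their flows preserve $A$.
\end{lemma}

\begin{proof}
The set $\cG$ contains $X$. It also contains the fields $(KY,0)$ and $(0,KY)$, for every vector field $Y$ on $M$, together with their images under the flow. A perpendicular Jacobi field $J$ that is symplectically orthogonal to all of these satisfies $KJ=KJ'=0$ at all times. Thus $J=E_0+tE_1$ with $E_0,E_1\in\cP$. This proves the first claim.

For the second we use Bony's criterion \cite{Bo}: the flow of a smooth field $Z$ preserves the closed set $A$ if and only if $Z\psi(a)=0$ whenever $\psi$ is smooth and $\psi|_A$ has a local maximum at $a$. For such $\psi$ and $a$ we have $X\psi(a)=0$. It remains to show that $d\psi$ vanishes on $F^s(a)$ and $F^u(a)$.

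Suppose that $d\psi(Y,-U^sY)\ne0$ for some $Y\in\cQ(a)$. The distance from $Y$ to $\cQ(w)$ tends to $0$ as $w\to a$, and $U^s$ is continuous. So the restriction of $d\psi$ to $F^s(w)$ has norm at least some $c>0$ for all $w$ in a small ball about $a$. Take $v$ near $a$ as in Lemma \ref{l:LY}, and follow the gradient of $\psi$ in the complete manifold $W^s(v)$. We stay in $A$ and in the ball for a definite length, and $\psi$ increases by a definite amount. Letting $v\to a$ contradicts maximality. The case of $F^u$ is the same.
\end{proof}

The smooth fields whose flows preserve $A$ form a $C^\infty$-module, by Bony's criterion. They also form a Lie algebra, since the flow of a bracket is a limit of compositions of flows. Let $\cD(v)$ be the span of the values at $v$ of the fields in $\cG$ and of their iterated brackets. Then $\cD$ is invariant under the flow, and $\dim\cD$ is lower semicontinuous.

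Choose a large set $B$ on which $\dim\cD$ and $\dim\cP$ are constant. Near each point of $B$, the bundle $\cD|_B$ has a frame of smooth fields whose flows preserve $A$. Their brackets are smooth combinations of them along $B$. The usual proof of the Frobenius theorem therefore partitions $B$ into smooth \emph{leaves} tangent to $\cD$.

We will shrink $B$ finitely many times. Every bundle and tensor below arises from smooth fields by linear algebra of constant rank and by differentiation along leaves. Each is thus locally the restriction to $B$ of a smooth object, and in particular is continuous on $B$.

\subsection*{The tangent spaces of the leaves}

Put $V=\{W:(0,W)\in\cD\}$. This space contains $\cQ$.

\begin{lemma}\label{l:V}
On $B$, the space $V$ is parallel along the flow and $V\times V\subset\cD$.
\end{lemma}

\begin{proof}
We have $\cD=\R X\oplus(\cQ\times\cQ)\oplus\cD_0$, where $\cD_0=\cD\cap(\cP\times\cP)$. On $\cP\times\cP$ the flow acts as $I+t\sigma$, with $\sigma(Y,W)=(W,0)$. The subspace $(I+t\sigma)\cD_0$ has polynomial Pl\"ucker coordinates, so it has a limit as $t\to\infty$. This limit is fixed by every $I+t\sigma$ and is thus $\sigma$-invariant.

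Let $\Pi$ be the orthogonal projection onto $\cD_0$. The continuous function $\|(I-\Pi)\sigma\Pi\|$ tends to $0$ along every orbit in $B$. It vanishes almost everywhere by recurrence, and hence everywhere. So if $W\in V\cap\cP$, then $(W,0)\in\cD$. Since $df^t(0,W)=(tW,W)$, the parallel translate of $W$ also lies in $V$. As $V=\cQ\oplus(V\cap\cP)$, both claims follow.
\end{proof}

Shrink $B$ so that $\dim V$ is constant. The intersection of a leaf with a sphere $T^1_xM$ is then a submanifold with tangent space $V$. Let $V^\perp\subset\cP$ be the orthogonal complement of $V$ in $v^\perp$, and let $\II:V\times V\to V^\perp$ be the second fundamental form of this submanifold of the sphere. The next computation is the main step.

\begin{lemma}\label{l:bracket}
The tensor $\II$ is parallel along the flow. If $\zeta_1=(Y_1,W_1)$ and $\zeta_2=(Y_2,W_2)$ are sections of $V\times V$, then
\begin{equation}\label{e:bracket}
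[\zeta_1,\zeta_2]\equiv\bigl(\II(W_1,Y_2)-\II(W_2,Y_1),\,0\bigr)\mod \R X\oplus(V\times V).
\end{equation}
\end{lemma}

\begin{proof}
Modulo $\R X\oplus(V\times V)$, the bracket is a tensor with values in $V^\perp\times V^\perp$, and it commutes with the flow. Fix a geodesic with tangent vectors in $B$, and a parallel field $E\in V^\perp$ along it. Let $I,J$ be Jacobi fields with values in $V$. Evaluate the tensor on $(I,I')$ and $(J,J')$ at time $t$, and let $b(t)$ be the inner product of its horizontal part with $E$. The flow acts on $V^\perp\times V^\perp$ by the shear. Hence $b''=0$, and $b'$ is the inner product of the vertical part with $E$.

The connection has no torsion, so the horizontal part of $[\zeta_1,\zeta_2]$ is $\nabla_{\zeta_1}Y_2-\nabla_{\zeta_2}Y_1$. Splitting each $\zeta_i$ into its vertical and horizontal parts gives
$$
b=\langle SI',J\rangle-\langle SJ',I\rangle+\langle\Xi I,J\rangle .
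$$
Here $S(t)$ is the symmetric operator on $V$ given by $\langle\II(\cdot,\cdot),E\rangle$, and $\Xi(t)$ is a skew-symmetric operator on $V$. Differentiating and using the Jacobi equation, we find
\begin{equation}\label{e:b'}
b'=\langle(S'+\Xi)I',J\rangle-\langle(S'+\Xi)J',I\rangle+\langle([S,K]+\Xi')I,J\rangle .
\end{equation}
We may prescribe $I,I',J,J'\in V$ freely at any one time. If $I=J=0$ at that time, then $b''=2\langle\Xi I',J'\rangle$ there. Hence $\Xi\equiv0$. If instead $I=J'=0$, then $b''=\langle(S''+[S,K])I',J\rangle$. Since $S''$ is symmetric and $[S,K]$ is skew-symmetric, we conclude that
$$
S''=0\qquad\text{and}\qquad[S,K]=0 .
$$

So $S(t)$ is an affine function of $t$. Almost every orbit returns to a compact subset of $B$, on which $\II$ is bounded. Thus $S'=0$ almost everywhere, and then everywhere on $B$. Now \eqref{e:b'} gives $b'=0$, and \eqref{e:bracket} follows.
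\end{proof}

Let $H(v)\subset T_{\pi v}M$ be the span of $v$, of $V$, and of the values of $\II$. It is parallel along the flow. Shrink $B$ so that $\dim H$ is constant.

\begin{lemma}\label{l:split}
On $B$ we have $\cD=H\times V$.
\end{lemma}

\begin{proof}
Put $\cE=H\times V$. It is invariant under the flow, and it is contained in $\cD$ by \eqref{e:bracket}. The bracket induces a tensor $\tau$ on pairs of vectors of $\cE$, with values in $TT^1M/\cE$. We claim that $\tau(\zeta_1,\zeta_2)=0$ whenever $\zeta_1\in\R X\oplus(\cQ\times\cQ)$.

For $\zeta_1=X$ this is the invariance of $\cE$. For $\zeta_1,\zeta_2\in V\times V$ it follows from \eqref{e:bracket}. There remains the case where $\zeta_1$ is in $F^s$ or $F^u$, and $\zeta_2=(Y,0)$ with $Y\in H\cap V^\perp\subset\cP$.

Suppose that $\zeta_1\in F^s$, at a typical point. Then $df^t\zeta_1$ decays exponentially by Lemma \ref{l:exp}, while $df^t\zeta_2$ has constant length. So
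$$
df^t\tau(\zeta_1,\zeta_2)=\tau(df^t\zeta_1,df^t\zeta_2)
$$
is exponentially small at the times of return to a compact subset of $B$. But $TT^1M/\cE$ is a quotient of $\cP\times\cP$, on which $df^{-t}$ has norm $O(t)$. Hence $\tau(\zeta_1,\zeta_2)=0$. Reversing time handles $F^u$, and continuity extends the claim to all of $B$.

The fields in $\cG$ are tangent to $\cE$ along $B$. By the claim and induction, so is every bracket $[Z_1,[Z_2,\dots[Z_{k-1},Z_k]\dots]]$ of such fields. These brackets span $\cD$.
\end{proof}

\begin{lemma}\label{l:local}
A small piece $L$ of a leaf projects onto a totally geodesic submanifold $N_L$, with tangent spaces $H$, along which all mixed curvatures vanish.
\end{lemma}

\begin{proof}
The map $\pi|_L$ has constant rank. So $L$ fibers over a submanifold $N_L$, and $T_xN_L=H(w)$ for every $w$ in the fiber $L_x$. By the definition of $H$, the set $L_x$ spans $T_xN_L$.

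Since $H\times\{0\}$ is tangent to $L$, the parallel translates of $w\in L_x$ along short curves in $N_L$ remain in $L$. In particular they remain tangent to $N_L$. So the second fundamental form of $N_L$ vanishes on $T_xN_L\times L_x$, and hence identically.

If $E\perp T_xN_L$, then $E\in\cP(w)$ for all $w\in L_x$. The semidefinite quadratic form $w\mapsto\langle R(w,E)E,w\rangle$ thus vanishes on $L_x$, and therefore on its span.
\end{proof}

\subsection*{Completeness}

We lift everything to $\tM$ and keep the same notation. Since $U^s$ takes values in $\cQ\subset V$, the continuous distribution
$$
\cD^s=\{(Y,-U^sY):Y\in H\}
$$
is contained in $\cD$. Let $\Sigma(v)$ be the set of vectors that can be joined to $v\in B$ by a piecewise $C^1$ curve in $B$ tangent to $\cD^s$. For $t\ge0$, the map $f^t$ does not increase the length of the projection of such a curve. So the vectors in $\Sigma(v)$ are asymptotic to $v$.

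By Peano's theorem, short curves in $N_L$ lift to curves in $L$ tangent to $\cD^s$. Thus a neighborhood of $v$ in $\Sigma(v)$ is the graph of $a_v$ over a neighborhood of $\pi v$ in $N_L$. The size of this neighborhood is uniform for $v$ in a compact subset of $B$. It follows that $\pi$ identifies $\Sigma(v)$ with a totally geodesic submanifold, possibly incomplete, whose mixed curvatures vanish. We give $\Sigma(v)$ the metric of this submanifold.

\begin{lemma}\label{l:complete}
For $\mu$-a.e.~$v$, the manifold $\Sigma(v)$ is complete.
\end{lemma}

\begin{proof}
Let $\rho(v)\in(0,\infty]$ be the infimum of the lengths of the paths in $\Sigma(v)$ that start at $v$ and leave every compact subset. A path of finite length converges in $A$, and it leaves every compact subset of $\Sigma(v)$ exactly when its limit is not in $B$. Since $B$ is invariant and $f^t$ does not increase lengths, $\rho(f^tv)\le\rho(v)$ for $t\ge0$. By ergodicity, $\rho$ is almost everywhere equal to a constant $\rho_0$.

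Next we check that $\rho$ is lower semicontinuous. By the Hopf--Rinow argument, $\rho(v)>r$ if and only if all geodesics of $\Sigma(v)$ from $v$ extend to length $r$. These geodesics are the curves $s\mapsto a_v(\exp sY)$ with $Y\in H(v)$, and together they fill a compact subset of $B$. If $v'\in B$ is close to $v$, the corresponding geodesics from $v'$ stay close to this compact set as long as they exist. Their limit points are in $A$, and hence in $B$, so they too extend to length $r$.

Since $A$ is the support of $\mu$, it follows that $\rho\le\rho_0$ on all of $B$, and that $\{\rho>r\}$ is open and dense in $B$ for every $r<\rho_0$.

Suppose that $\rho_0<\infty$. Near a point of $B$, choose a smooth orthonormal frame $e_1,\dots,e_k$ of $H$. For a unit vector $u\in\R^k$ put $e_u=\sum u_ie_i$. The equation $\dot y=e_u(a_w(y))$ is $C^1$ in $y$ and continuous in $w$. Its solution with $y(0)=\pi w$ defines a continuous local flow $\Psi^s_u(w)=a_w(y(s))$ on $B$, which preserves each $\Sigma(w)$.

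Choose a small $s>0$, finitely many vectors $u$, and a nonempty open set $O\subset B$ with the following property. For $w\in O$, each point of the sphere of radius $s$ about $w$ in $\Sigma(w)$ is within $s/2$ of one of the points $\Psi^s_u(w)$. The maps $\Psi^s_u$ are local homeomorphisms of $B$, and $\{\rho>\rho_0-s/4\}$ is open and dense. So some $w\in O$ is sent into this set by all of them.

A path from $w$ that leaves every compact set must cross the sphere of radius $s$. After that it has length at least $\rho_0-s/4-s/2$. Thus $\rho(w)\ge\rho_0+s/4$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
For a.e.~$v$, the submanifold $N=\pi\Sigma(v)$ is complete and hence neutral. The vectors of $T^1N$ asymptotic to $v$ form the set $\Sigma(v)\subset A$.

Suppose that $M$ has rank one. If $\mu(\Reg)=1$, we argue as in \cite{BBFS}. The measure $\mu$ is hyperbolic by Lemma \ref{l:exp}, and it has absolutely continuous unstable conditionals by \cite{LY}. So its forward generic points have positive volume \cite{BP}. They lie in the open invariant set $\Reg$, and the ergodicity of $\mu_L$ gives $\mu=\mu_L$.

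Thus $A\subset\Sing$ if $\mu\ne\mu_L$. If we had $N=\tM$, then $A$ would contain every vector pointing to the endpoint of $\gamma_v$. Minimality of the boundary action would give $A=T^1M$, which is impossible.

For the converse, let $N$ be neutral and let $Z$ be the closure of the projection of $T^1N$. It suffices to show that $P(Z,\varphi^u)\ge0$. This is clear if $\dim N=1$, since $\varphi^u$ then vanishes on $Z$. Otherwise fix a small $\delta$. Let $D\subset T^1N$ be a ball of diameter less than $\delta$ in an unstable horospherical leaf of $N$. We measure distances and volumes in the horospheres of $N$. By neutrality, the Jacobian of $f^T$ on $D$ is $\exp(-\int_0^T\varphi^u)$.

Choose $\mathcal T\subset D$ so that $f^T\mathcal T$ is a maximal $\delta$-separated subset of $f^TD$. The backward flow does not expand unstable horospheres. So $D$ is covered by sets, one for each $w\in\mathcal T$, that stay within $\delta$ of the orbit of $w$ during $[0,T]$ and whose images under $f^T$ have bounded volume. Therefore
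$$
\mathrm{vol}(D)\le C\sum_{w\in\mathcal T}\exp\Bigl(T\omega(\delta)+\int_0^T\varphi^u(f^tw)\,dt\Bigr),
$$
where $\omega(\delta)\to0$ as $\delta\to0$ by the uniform continuity of $\varphi^u$.

Two points of $\mathcal T$ are at horospherical distance exactly $\delta$ at some time in $[0,T]$. Horospheres have bounded curvature, so the footpoints are then at least $\delta/2$ apart in $M$. Hence $\mathcal T$ projects to a $(T,\delta/2)$-separated subset of $Z$. The variational principle gives $P(Z,\varphi^u)\ge-\omega(\delta)$, and we let $\delta\to0$.
\end{proof}

\section{Proof of Theorem \ref{t:criterion}}

Theorem \ref{t:main} and the ergodic decomposition show that (i) and (ii) are equivalent. We saw that every ergodic equilibrium state other than $\mu_L$ is carried by $\Sing$. Since the pressure of $\Sing$ is attained, (ii) and (iii) are equivalent.

If (iii) holds, then $P(\Sing,q\varphi^u)<P(q\varphi^u)$ for $q$ near $1$, by continuity. By \cite[Theorem A]{BCFT} the equilibrium state is unique for these $q$, so the pressure is differentiable there.

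Assume (ii). Fix $x\in\tM$ and $T\ge1$. Spheres are at least as convex as horospheres. So the map $w\mapsto\gamma_w(T)$, from $T^1_x\tM$ to the sphere of radius $T$, has Jacobian at least $c\exp(-\int_0^T\varphi^u(f^tw)\,dt)$. The part of this sphere inside a ball of radius $\delta$ has bounded area. Integrating over $x$, we see that for small $\delta$ the $(T,\delta)$-Bowen ball about $v$ has Liouville measure at most
$$
C\exp\Bigl(T\omega(\delta)+\int_0^T\varphi^u(f^tv)\,dt\Bigr).
$$
Summing over a maximal separated set and letting $\delta\to0$, we obtain
$$
\limsup_{T\to\infty}\frac1T\log\int\exp\Bigl(s\int_0^Tg\circ f^t\,dt\Bigr)dm\le P(\varphi^u+sg).
$$
By (ii), the right side is $s\int g\,d\mu_L+o(s)$. Chebyshev's inequality, with small $s$ of either sign, gives (iv).

Finally, let $N$ be a proper neutral submanifold. Choose a smooth $g\ge0$ that vanishes near $\Sing$ but not identically, so that $\int g\,d\mu_L>0$. For large $T$, Lemma \ref{l:slow} shows that $g$ vanishes during $[0,T]$ along the orbit of every vector within $T^{-4}$ of a fixed vector of $T^1N$. These vectors have measure at least $cT^{-4(2n-1)}$. Thus (iv) fails in the manner claimed. \qed

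\section{Proof of Theorem \ref{t:list}}

Suppose that $\tM$ contains no flat plane. It is then Gromov hyperbolic \cite[III.H.1.5]{BH} and satisfies the uniform visibility axiom \cite{Eb72}. We use the latter in the following form: a geodesic segment that subtends an angle of at least $\pi/8$ at a point passes within a fixed distance $C_0$ of that point.

Two complete totally geodesic submanifolds are \emph{parallel} if their Hausdorff distance is finite. We measure the distance between two tangent $k$-planes by the Hausdorff distance between their unit spheres in $T^1\tM$. By Lemma \ref{l:slow}, if $N$ is neutral, $N'$ is complete and totally geodesic, and $T_yN$ is within $\eta\le\eta_0$ of $T_{y'}N'$, then
\begin{equation}\label{e:close}
\text{the ball of radius $\eta^{-1/4}$ about $y'$ in $N'$ lies within $\eta^{1/2}$ of $N$.}
\end{equation}
Nearby neutral submanifolds thus separate at most polynomially fast, while their volume grows exponentially. The next lemma exploits this difference.

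\begin{lemma}\label{l:isolated}
There is $\epsilon>0$ such that two neutral submanifolds of the same dimension $k\ge2$ are parallel whenever they have tangent planes within $\epsilon$ of each other.
\end{lemma}

\begin{proof}
Suppose that $T_{x_0}N$ is within $\epsilon$ of a tangent plane of $N'$, and that $N$ and $N'$ are not parallel. The convex function $u=d(\cdot,N')$ on $N$ is then unbounded. Let $u^*(r)$ be its maximum on the ball of radius $r$ about $x_0$, and choose $r_1$ with $u^*(r_1)=1$. By \eqref{e:close}, $u^*(1)\le\epsilon^{1/2}$ and $r_1>\epsilon^{-1/4}$.

We first find a point where $u$ has a gradient that is not too small, at the center of a large ball on which $u\le1$. Consider a geodesic from $x_0$ that reaches $\{u=1\}$ at time $r_1$. For $1\le T\le r_1-1$, it stays within $u^*(r_1-T)$ of $N'$ during $[r_1-T-1,r_1-T]$. So its velocity at time $r_1-T$ is within $Cu^*(r_1-T)$ of $T^1N'$. Lemma \ref{l:slow} then gives
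$$
u^*(r_1-T)\ge cT^{-4},
$$
where $c>0$ depends only on $M$.

Fix a large integer $T_0$, in particular with $\sum_{T\ge T_0}e^{-\sqrt T}<cT_0^{-4}/2$. Take $\epsilon$ so small that $\epsilon^{1/2}<cT_0^{-4}/2$ and $\epsilon^{-1/4}>T_0+1$. Telescoping shows that there is an integer $T\ge T_0$ such that $r=r_1-T\ge1$ and
$$
u^*(r)-u^*(r-1)\ge e^{-\sqrt T}.
$$
Let $p$ be a point at distance $r$ from $x_0$ with $u(p)=u^*(r)$. By convexity $|\nabla u(p)|\ge e^{-\sqrt T}$. Also $u\le1$ on the ball of radius $T$ about $p$.

Since $k\ge2$, there is an arc of directions of length $\pi/4$ in $T^1_pN$ that starts at the direction of $\nabla u(p)$. It determines a path on the sphere of radius $T$ about $p$. The segment joining the endpoints of this path passes within $C_0$ of $p$. By exponential divergence \cite[III.H.1.6]{BH}, the path contains at least $e^{c'T}$ points $y$ at mutual distance at least $1$, where $c'>0$ depends only on $M$.

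To each such $y$ attach the pair $(T_yN,T_{y'}N')$, where $y'$ is the point of $N'$ nearest to $y$. As $d(y,y')\le1$, these pairs lie in a fixed compact subset of a manifold, modulo $\Gamma$. Put $\eta=\exp(-T^{2/3})$. That compact set is covered by at most $C\eta^{-C}$ sets of diameter $\eta$. So there are points $y_0,\dots,y_\ell$ with $\ell\ge e^{c'T/2}$, and elements $g_i\in\Gamma$, such that $g_i$ moves the pair at $y_i$ to within $\eta$ of the pair at $y_0$. The $g_i$ are distinct, because the $y_i$ are $1$-separated.

We claim that every $g_i$ moves $p$ a bounded distance. We have $d(p,y_i)=T$ and $d(p',y_i')\le T$, while $T<\eta^{-1/4}$. By \eqref{e:close}, $g_ip$ is within $\eta^{1/2}$ of a point $z_i\in N$, and $g_ip'$ is within $\eta^{1/2}$ of $N'$. Hence
$$
u(z_i)\le u(p)+2\eta^{1/2}\qquad\text{and}\qquad d(y_0,z_i)\le T+1 .
$$
Convexity gives $\langle\nabla u(p),\exp_p^{-1}z_i\rangle\le2\eta^{1/2}$, and $\eta^{1/2}e^{\sqrt T}$ is small. So if $d(p,z_i)\ge1$, the direction from $p$ to $z_i$ makes an angle of at least $3\pi/8$ with $\nabla u(p)$. The segment $[y_0,z_i]$ then subtends an angle of at least $\pi/8$ at $p$, and
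$$
T+1\ge d(y_0,z_i)\ge T+d(p,z_i)-2C_0 .
$$
In all cases $d(p,g_ip)\le2C_0+2$.

The number of elements of $\Gamma$ with this property is bounded independently of $p$. This contradicts $\ell\ge e^{c'T/2}$ if $T_0$ was chosen large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:list}]
(a) The Grassmann bundles of $M$ are compact. By Lemma \ref{l:isolated}, the neutral submanifolds of dimension at least two therefore form finitely many parallel classes modulo $\Gamma$.

Let $N$ represent a class, and let $\Lambda$ be the stabilizer of the class. There are finitely many points $x_i\in N$ such that each plane $T_xN$ is moved to within $\epsilon$ of some $T_{x_i}N$ by an element $g\in\Gamma$. By Lemma \ref{l:isolated}, $g\in\Lambda$. So $N$ lies in the $\Lambda$-orbit of a compact set.

The union of the submanifolds parallel to $N$ is a closed convex product $N\times\Theta$, on which $\Lambda$ acts by product isometries \cite[\S2]{BGS}. The set $\Theta$ is compact, since a ray in it would produce a flat half-plane and then a flat plane. So $\Lambda$ fixes the circumcenter of $\Theta$, and acts freely and cocompactly on the corresponding slice $\tM_j$. The quotient $M_j$ has rank one, because higher rank would produce flats \cite{BBE}.

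(b) The potential $\varphi^u$ vanishes on neutral geodesics, so every invariant measure carried by them is an equilibrium state. Such a measure has zero entropy, by Ruelle's inequality.

Let $\Theta_j'\subset\Theta_j$ be the closed set of neutral slices, and put $\Omega_j=(T^1\tM_j\times\Theta_j')/\Lambda_j$. The natural map $\Omega_j\to T^1M$ is finite-to-one, and the projection $\Omega_j\to T^1M_j$ is an isometric extension. Both commute with the flows and preserve entropy. By neutrality, the two geometric potentials pull back to the same function on $\Omega_j$. So an invariant measure on $\Omega_j$ gives an equilibrium state of $M$ exactly when it gives one of $M_j$. In particular, the measures listed in (b) are equilibrium states.

Let $\mu$ be an ergodic equilibrium state. By Theorem \ref{t:main}, there is a least $k$ such that $\mu$-a.e.~vector is tangent to a neutral submanifold of dimension $k$. If $k=1$ we are done. Otherwise $\mu$ lifts to an ergodic measure on some $\Omega_j$ with $\dim M_j=k$. The projection of this lift to $T^1M_j$ must be $\mu_L(M_j)$. If it were not, Theorem \ref{t:main} applied to $M_j$ would give proper neutral submanifolds $N_1\subset\tM_j$ tangent to almost every vector. The submanifolds $N_1\times\{c\}$ with $c\in\Theta'_j$ are neutral in $\tM$, contradicting the choice of $k$.

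It remains to find the invariant measures on $\Omega_j$ that project to $\mu_L(M_j)$. Disintegrating one gives a flow-invariant, $\Lambda_j$-equivariant map $v\mapsto\theta_v$ from $T^1\tM_j$ to the probability measures on $\Theta'_j$. The group acts isometrically on the target, for the Wasserstein metric. Lusin's theorem and Birkhoff's theorem then show that, on a set of full measure, $\theta_v$ is constant along Pesin stable and unstable manifolds. By Lemmas \ref{l:exp} and \ref{l:LY}, these manifolds are entire horospherical leaves.

The Hopf argument that proves the ergodicity of $\mu_L$ \cite{BB,Bu} uses only this constancy and absolute continuity. It shows that $\theta_v$ is almost everywhere constant on a nonempty open subset of $\Reg$. Hence $\theta_v$ is almost everywhere constant on the vectors whose forward endpoint lies in some nonempty open subset of the sphere at infinity of $\tM_j$. The translates of this subset cover the sphere, by minimality, and the sphere is connected. So $\theta_v$ is almost everywhere equal to a single measure $\theta$, which must be $G_j$-invariant. The ergodic measures correspond to the extremal $\theta$, that is, to single $G_j$-orbits.

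(c) An equilibrium state satisfies $\int\varphi^u\,d\mu=-h(\mu)$. So $P(q\varphi^u)$ is differentiable at $q=1$ exactly when all equilibrium states for $\varphi^u$ have the same entropy. By (b), the entropies of the ergodic ones are the positive numbers $h(\mu_L(M_j))$, together with $0$ if there is a neutral geodesic.
\end{proof}

\end{document}
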